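\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\LL}{\mathscr L}
\newcommand{\HH}{\mathscr H}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{\bf Universality of long-range correlations\\ in boundary-driven gradient lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
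\noindent
We study one-dimensional exclusion processes with arbitrary positive, finite-range gradient rates that are reversible for the Bernoulli measures, placed between reservoirs of arbitrary densities in $(0,1)$. Neither integrability nor duality is assumed. We prove that, for every $n$, the joint cumulant of $n$ macroscopically separated occupation numbers in the steady state equals $N^{1-n}f_n$, up to an error $O(N^{-n+\epsilon})$. The function $f_n$ is the one predicted by Macroscopic Fluctuation Theory. Two models have the same family $(f_n)$ exactly when their diffusivities are proportional. For this class of systems, this answers a question of Frassek and Giardin\`a. The main step is a theorem of Lee--Yang type for the steady state: the generating function of the density has no zeros in a complex ball independent of $N$, and its logarithm equals the macroscopic prediction up to a bounded error.
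\end{abstract}

\section{Introduction}

A diffusive system kept between two reservoirs at different densities reaches a steady state that locally looks like equilibrium. The difference appears in the correlations, which are weak but extend over the whole sample. For a chain of length $N$ one expects the joint cumulants of the occupation numbers to satisfy
\begin{equation}\label{eq:conj}
\lim_{N\to\infty}N^{n-1}\kappa_n\big(\eta_{\lfloor Nu_1\rfloor},\dots,\eta_{\lfloor Nu_n\rfloor}\big)=f_n(u_1,\dots,u_n),\qquad 0<u_1<\dots<u_n<1,
\end{equation}
with functions $f_n$ that depend on the dynamics only through its transport coefficients. For $n=2$ this is Spohn's prediction from fluctuating hydrodynamics \cite{Sp}. For general $n$ it is a prediction of Macroscopic Fluctuation Theory (MFT) \cite{B07,B09,MFT}.

As far as we know, a non-zero limit in \eqref{eq:conj} has been proved for $n\ge2$ only in models whose correlation functions obey closed equations. For the symmetric simple exclusion process (SSEP) see \cite{Sp,LMO} for $n=2$ and \cite{DLS} for all $n$. For other models with a dual process, the dependence on the reservoir densities was found in \cite{FRS}. Frassek and Giardin\`a \cite{FG} solved the harmonic process and observed that its first cumulants are those of SSEP up to signs and constants. They asked how universal the functions $f_n$ are among boundary-driven diffusive systems.

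The goal of this paper is to prove \eqref{eq:conj}, {\em for all $n$ and arbitrarily far from equilibrium}, for a class of systems with no exact solution: the gradient lattice gases with Bernoulli equilibrium measures. For gradient gases the steady density profile is known \cite{ELS}. In particular cases, so are the dynamical and stationary large deviations \cite{BG,FLM,Fa}. Non-equilibrium density fluctuations are studied in \cite{JM,LS}. These results do not reach \eqref{eq:conj}. For $n\geq3$ the functions $f_n$ are invisible in a Gaussian limit, and a large deviation principle cannot be differentiated.

Here is the simplest example. Each site $1\le x\le N-1$ holds at most one particle, and $a>-1/2$ is a parameter.
\begin{itemize}
\item In the bulk, the contents of $x$ and $x+1$ are exchanged at rate $1+a(\eta_{x-1}+\eta_{x+2})$.
\item At the two ends, the occupation number is resampled with density $\rho_L$, respectively $\rho_R$.
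\end{itemize}
For $a\neq0$ the equation for the $n$-point function involves the $(n+1)$-point function. We show that \eqref{eq:conj} holds nevertheless, and that $f_n$ is determined by the diffusivity $1+2a\rho$.

Our proof studies the generating function of the density in a {\em complex} field. We conjugate the generator by a product of single-site matrices that follows a complex solution of the Hamilton equations of MFT. These equations cancel all the terms that grow with $N$, and what is left is a small perturbation of the original generator. This gives an upper bound on the generating function that is sharp up to a constant. Analyticity turns the upper bound into asymptotics for all cumulants of smooth linear statistics. A regularity estimate then leads from smooth statistics to single sites.

\paragraph{Organization of the article.}
Section~\ref{sec:model} contains the model and the results. Section~\ref{sec:alg} describes the generator in terms of creation and annihilation operators, and Section~\ref{sec:sim} constructs the similarity transformation. Section~\ref{sec:weight} provides a norm adapted to the steady state. Section~\ref{sec:reg} proves the regularity estimate. The main results are proved in Section~\ref{sec:proofs}.

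\section{Model and results}\label{sec:model}

Let $\Lambda=\{1,\dots,N-1\}$. A function of finitely many variables $\eta_x\in\{0,1\}$ is identified with the polynomial, affine in each variable, that represents it. Its value at a point $r=(r_x)$ is then its mean under the product measure $\nu_r$ with densities $r_x$, and this makes sense for complex $r$. We write $\partial_x=\partial/\partial\eta_x$, and $\tau_x$ for translations. For a function $v$ on $[0,1]$ we put $v_x=v(x/N)$ and $v\cdot\eta=\sum_{x\in\Lambda}v_x\eta_x$.

The letters $C$ and $\gamma$ denote a large and a small positive constant. They are independent of $N$ and may change from line to line. All estimates are meant for $N$ large enough.

\subsection{Process definition}

\begin{definition}[Gradient rates]
A gradient rate is a local function $c:\{0,1\}^{\mathbb Z}\to(0,\infty)$ that does not depend on $\eta_0,\eta_1$ and satisfies, for some local function $\phi$,
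\begin{equation}\label{eq:grad}
c(\eta)(\eta_0-\eta_1)=\phi-\tau_1\phi .
\end{equation}
\end{definition}

\begin{definition}[The process]
Fix a gradient rate and $\rho_L,\rho_R\in(0,1)$. Let $c_x$ and $\phi_x$ be obtained from $\tau_xc$ and $\tau_x\phi$ by inserting the boundary values $\eta_y=\rho_L$ for $y\le0$ and $\eta_y=\rho_R$ for $y\ge N$. The process on $\{0,1\}^\Lambda$ has generator
\begin{equation}
\LL=-N^2\sum_{x=0}^{N-1}c_x\nabla_x,\qquad \nabla_x=1-\pi_x .
\end{equation}
Here $\pi_x$ exchanges $\eta_x$ and $\eta_{x+1}$ for $1\le x\le N-2$, while $\pi_0F=F|_{\eta_1=\rho_L}$ and $\pi_{N-1}F=F|_{\eta_{N-1}=\rho_R}$. We denote by $\mu$ its unique stationary state and by $\kappa_n$ the joint cumulants under $\mu$.
\end{definition}

The example of the introduction has $\phi=\eta_0+a(\eta_{-1}\eta_0+\eta_0\eta_1-\eta_{-1}\eta_1)$. We shall use the notation $\Gamma(F,G)=\LL(FG)-F\LL G-G\LL F$.

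\subsection{Basic properties}

Evaluating at a constant density $\rho$, define
\[
\chi(\rho)=\rho(1-\rho),\qquad \Phi(\rho)=\phi(\rho),\qquad D(\rho)=c(\rho),\qquad \sigma=D\chi .
\]
These are polynomials. We call $D$ the diffusivity and $\sigma$ the mobility. Applying $\partial_y$ to \eqref{eq:grad} gives
\begin{equation}\label{eq:einstein}
(\partial_y\phi)(\rho)=D(\rho)\,\delta_{y,0},\qquad\text{hence}\qquad \Phi'=D>0 .
\end{equation}
The stationary profile $\bar\rho$ is defined by $\Phi(\bar\rho(u))=(1-u)\Phi(\rho_L)+u\Phi(\rho_R)$. We write $\nu=\nu_{\bar\rho}$, and $\bar\chi,\bar D,\bar\sigma$ for $\chi(\bar\rho),D(\bar\rho),\sigma(\bar\rho)$.

The Hamiltonian of MFT and its derivative with respect to the density are
\[
\HH(r,H)=\int_0^1\big[\sigma(r)H'^2-\Phi(r)'H'\big]du,\qquad \G(r,H)=D(r)H''+\sigma'(r)H'^2 .
\]
The Hamilton equations read
\begin{equation}\label{eq:ham}
\dot r=\Phi(r)''-2\big(\sigma(r)H'\big)',\qquad \dot H=-\G(r,H).
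\end{equation}
Let $\mathcal B$ be the space of complex $h\in C^4[0,1]$ with $h=h'=h''=0$ at both ends, and let $\|h\|$ be the $C^4$ norm.

\begin{proposition}[Macroscopic trajectory]\label{prop:traj}
For $h$ in a small ball of $\mathcal B$, the system \eqref{eq:ham} has a solution on $t\le0$ such that $H(0)=h$ and $(r,H)=(\bar\rho,0)$ at $u=0,1$. It is the only small solution in the H\"older class of Section~\ref{sec:traj}. It is holomorphic in $h$ and satisfies
\begin{equation}\label{eq:decay}
\|r(t)-\bar\rho\|_{C^3}+\|H(t)\|_{C^3}\le C\|h\|e^{\gamma t}.
\end{equation}
\end{proposition}

\begin{definition}[Macroscopic pressure]
In terms of this solution, set
\begin{equation}\label{eq:P}
P(h)=\int_0^1h\,r(0)\,du-\int_{-\infty}^0\int_0^1\sigma(r)H'^2\,du\,dt .
\end{equation}
We denote by $P_n[h_1,\dots,h_n]$ the $n$-th derivative of $P$ at $h=0$.
\end{definition}

Since $P$ is the action of a trajectory of zero energy, it solves $\HH(\delta P/\delta h,h)=0$. This is the Hamilton--Jacobi equation from which the correlations are predicted in \cite{B07,B09}.

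\subsection{Main results}

The following results hold for every gradient rate and all $\rho_L,\rho_R\in(0,1)$. Let $\mathcal O_n$ be the set of points of $(0,1)^n$ with distinct coordinates.

\begin{theorem}[Long-range correlations]\label{th:corr}
For every $n\ge1$ there is a continuous function $f_n$ on $\mathcal O_n$ such that
\begin{equation}\label{eq:kernel}
P_n[h_1,\dots,h_n]=\int f_n(u_1,\dots,u_n)\prod_{i=1}^nh_i(u_i)\,du_i
\end{equation}
whenever $h_1,\dots,h_n\in C_c^\infty(0,1)$ have disjoint supports. For every $\epsilon>0$,
\begin{equation}
N^{n-1}\kappa_n(\eta_{x_1},\dots,\eta_{x_n})=f_n\Big(\frac{x_1}N,\dots,\frac{x_n}N\Big)+O(N^{-1+\epsilon}),
\end{equation}
uniformly for $x/N$ in compact subsets of $\mathcal O_n$.
\end{theorem}

It rests on the following description of the generating function $Z_N(h)=\mu(e^{h\cdot\eta})$.

\begin{theorem}[Zero-free region]\label{th:zero}
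There is $\varepsilon_0>0$ such that, for all large $N$ and all $h\in\mathcal B$ with $\|h\|\le\varepsilon_0$,
\begin{equation}\label{eq:zero}
Z_N(h)\ne0\qquad\text{and}\qquad|\log Z_N(h)-NP(h)|\le C\|h\| .
\end{equation}
Consequently, for all $n\ge1$ and $h_1,\dots,h_n\in\mathcal B$,
\begin{equation}\label{eq:smeared}
\big|\kappa_n(h_1\cdot\eta,\dots,h_n\cdot\eta)-NP_n[h_1,\dots,h_n]\big|\le C^nn!\prod_{i=1}^n\|h_i\| .
\end{equation}
\end{theorem}

\begin{corollary}[Universality classes]\label{cor:univ}
Let $\rho_L\ne\rho_R$. Two gradient rates give the same functions $(f_n)_{n\ge1}$ if and only if their diffusivities are proportional. Moreover $f_1=\bar\rho$ and
\begin{equation}\label{eq:f2}
f_2(u_1,u_2)=\int_0^\infty\int_0^1\bar\sigma''(v)\,p_t(v,u_1)\,p_t(v,u_2)\,dv\,dt ,
\end{equation}
where $p_t$ is the kernel of $\exp(t\bar D\partial_u^2)$ with Dirichlet boundary conditions.
\end{corollary}

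\subsection{Discussion and open problems}

\paragraph{Comparison to the solvable models.}
Every gradient gas with constant diffusivity has the same functions $f_n$ as SSEP. An example is $c=1+a(\eta_{-1}+\eta_2-\eta_{-2}-\eta_3)$ with $0<|a|<1/2$, whose moment equations do not close. At distinct sites, the SSEP moments \cite{DLS} are the scaled factorial moments of the harmonic process \cite{FG} at $2s=-1$. Those moments depend on the spin $s$ and on $N$ only through $x_i/N$ and $2sN$. Hence, for all these gases, $f_n$ is $(-1)^{n-1}/(2s)$ times the limiting function of the harmonic process.

\paragraph{Sign of the correlations.}
Formula \eqref{eq:f2} is Spohn's prediction \cite{Sp}. It confirms the criterion of \cite{B07}: if $\bar\sigma''$ has a constant sign, then $f_2$ has that sign. The sign of $\bar\sigma''$ is that of $(\sigma'/D)'(\bar\rho)$. In the example of the introduction $(\sigma'/D)'(0)=2a-2$. So for $a>1$ and small unequal reservoir densities the correlations are positive, unlike those of SSEP.

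\paragraph{Proof strategy and related methods.}
Spin coherent states were used to derive the MFT action, at a formal level, in \cite{TKL}. Conjugating along a classical trajectory goes back to Hepp \cite{He}. Our transformation can also be seen as a space-time dependent version of the local rotations of \cite{FG}. Lemma~\ref{lem:repl} is a one-dimensional variant of the main lemma of Jara and Menezes \cite{JM}. Far from equilibrium we replace $\nu$ by a Gaussian mixture of product measures. This is suggested by the exact mixture formulas of \cite{CFFGR,DFG}; quadratic tilts of product measures also appear in \cite{BD,Da}. Section~\ref{sec:reg} uses weights on the degree, as in \cite{Be}, and a spatial cutoff in the spirit of \cite{JLQY}. The interplay there between degree and wave number is reminiscent of the heuristics of \cite{De}. The only outside results used in the proofs are textbook ones, chiefly Schauder theory and Bonami's inequality.

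\paragraph{What is not covered.}
We do not treat all diffusive systems. The gradient condition is used in \eqref{eq:Vexp} and in Proposition~\ref{prop:conc}, the Bernoulli form of the equilibrium measures in Proposition~\ref{prop:frame}, and the dimension in Section~\ref{sec:alg}. We leave open the extension of \eqref{eq:conj} to non-gradient rates, to interacting equilibrium measures and to higher dimensions.

\section{Algebraic description}\label{sec:alg}

\subsection{Creation and annihilation operators}

Let $r$ be a real profile with bounded Lipschitz constant and values in a fixed compact subset of $(0,1)$. The estimates of this section are uniform in $r$, and norms refer to $L^2(\nu_r)$. In later sections $r=\bar\rho$ unless stated otherwise.

Put $\omega_x=(\eta_x-r_x)/\sqrt{\chi(r_x)}$. The functions $e^r_A=\prod_{x\in A}\omega_x$, $A\subset\Lambda$, form an orthonormal basis, and we write $e_A=e_A^{\bar\rho}$. Define
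\[
a_x=\sqrt{\chi(r_x)}\,\partial_x,\qquad a_A=\prod_{x\in A}a_x,\qquad n_x=a_x^*a_x,\qquad \N=\sum_xn_x .
\]
Thus $a_x$ removes $x$ from the label of a basis vector. For $1\le x\le N-2$ let $\hat\pi_x$ exchange $x$ and $x+1$ in the label. Let $\hat\pi_0=1-n_1$ and $\hat\pi_{N-1}=1-n_{N-1}$. Set
\[
d_x=1-\hat\pi_x,\qquad \D=N^2\sum_{x=0}^{N-1}d_x,\qquad \|F\|_\D^2=\ip F{(1+\D)F},\qquad \|F\|_\N^2=\ip F{(1+\N)F}.
\]
Each $d_x$ is an orthogonal projection or twice one, and it commutes with $\N$. We note that
\begin{equation}\label{eq:odd}
Z\hat\pi_x=-\hat\pi_xZ\qquad\text{implies}\qquad 2Z=d_xZ+Zd_x .
\end{equation}

An operator is {\em local at $x$} if it has norm at most $C$ and acts only on sites within distance $R$ of $x$. A site, or a non-empty set, is {\em near the boundary} if it lies within distance $R$ of $0$ or $N$. The range $R$ depends only on the rates and will be enlarged finitely many times.

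Every operator has a unique normal ordered form $O=\sum o_{A,B}\,a_A^*a_B$. The terms with $B=\emptyset$ are determined by $O1$. Those with $A=\emptyset$ are determined by $O^\top1$, where $O^\top$ is the transpose for the bilinear form $\nu_r(FG)$. The other terms form the {\em mixed part} $O^\circ$.

\begin{lemma}[Basic inequalities]\label{lem:basic}
\begin{itemize}
\item[(i)] $\|a_xF\|^2\le CN^{-2}\min(x,N-x)\ip F{\D F}$. In particular $\|F\|_\N\le C\|F\|_\D$, and $N\|a_xF\|\le C\|F\|_\D$ for $x$ near the boundary.
\item[(ii)] If $r(0)=\rho_L$ and $r(1)=\rho_R$, then $N(\nabla_x-d_x)$ is local at $x$, and $\ip F{\D F}$ is comparable to $N^2\sum_x\|\nabla_xF\|^2$.
\item[(iii)] If each $\beta_x$ is a mean-zero function, local at $x$, then $\|\sum_xv_x\beta_xF\|^2\le C\|F\|_\N^2\sum_x|v_x|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\hat\pi_{x-1}\cdots\hat\pi_0F$ does not depend on $\eta_x$. Hence
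\[
\|a_xF\|\le\|F-\hat\pi_{x-1}\cdots\hat\pi_0F\|\le\sum_{y<x}\|d_yF\| .
\]
Apply Cauchy--Schwarz, and argue in the same way from the right end.

(ii) The matrix of $\pi_x$ is smooth in $r_x,r_{x+1}$ and equals $\hat\pi_x$ when they coincide. So $N(\nabla_x-d_x)$ is local. It kills constants, so each of its normal ordered terms ends with an annihilation operator. The two quadratic forms therefore bound each other up to $C\ip F{\N F}$. Since $\|\pi_x\|\le1+C/N$, the proof of (i) also works with $\pi$ in place of $\hat\pi$. Thus both forms dominate $\gamma\N$.

(iii) The normal ordered terms of $\sum v_x\beta_x$ that contain an annihilation operator are bounded by Cauchy--Schwarz. Call $b$ the sum of the remaining terms, which contain only creation operators. Then $\|bF\|^2=\|b^*F\|^2+\ip F{[b^*,b]F}$. The first term is of the kind just treated, and $\|[b^*,b]\|\le C\sum|v_x|^2$ by locality.
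\end{proof}

Write $Y^r(v)=N^{-1/2}\sum_xv_x(\eta_x-r_x)$.

\begin{lemma}[Replacement]\label{lem:repl}
Let $V=\sum\alpha_Be_B^r$, where the sum is over sets with $|B|\ge2$ and diameter at most $R$, and the $\alpha_B$ are real and bounded by $C$. Let $\varphi_1,\varphi_2,\dots$ be smooth real functions with dense span in $L^2(0,1)$. For every $\epsilon>0$ there are $K$ and $C_\epsilon$ such that
\[
|\ip F{VF}|\le\epsilon\|F\|_\D^2+C_\epsilon\sum_{k\le K}\|Y^r(\varphi_k)F\|^2 .
\]
\end{lemma}

\begin{proof}
Write $V=\sum_x\beta_x\omega_x$, where $\beta_x$ is a mean-zero function of $\eta_{x-R},\dots,\eta_{x-1}$. Divide $[0,1]$ into $J$ equal intervals and let $I_1,\dots,I_J$ be the corresponding blocks of $\Lambda$. Put $I_{J+1}=\{N\}$ and $\omega_N=0$, and let $\bar\omega_j$ be the average of $\omega_y$ over $I_j$. For $x\in I_j$ we have $\omega_x-\bar\omega_{j+1}=\sum_{y\ge x}\theta_{xy}(\omega_y-\omega_{y+1})$, where $\theta_{xy}$ is the fraction of $I_{j+1}$ to the right of $y$. Therefore
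\begin{equation}\label{eq:split}
V=\sum_{y\in\Lambda}\Theta_y(\omega_y-\omega_{y+1})+\sum_{j<J}\Big(\sum_{x\in I_j}\beta_x\Big)\bar\omega_{j+1},\qquad \Theta_y=\sum_{x\le y}\theta_{xy}\beta_x .
\end{equation}
The function $\Theta_y$ depends only on sites to the left of $y$ and is bounded by $CN/J$. By Lemma~\ref{lem:basic}(iii), $\|\Theta_yF\|\le C\sqrt{N/J}\,\|F\|_\N$.

As an operator, $\omega_y=a_y+a_y^*+k_yn_y$ with $k=(1-2r)/\sqrt{\chi(r)}$. So for $y\le N-2$ we have $\omega_y-\omega_{y+1}=Z_y+O(1/N)\,n_{y+1}$, where $Z_y$ acts on $y,y+1$ and anticommutes with $\hat\pi_y$. For $y=N-1$, each term of $\omega_y$ has a factor $n_y=d_y$ on one side. By \eqref{eq:odd}, the first sum in \eqref{eq:split} contributes at most
\[
C\sum_y\|d_yF\|\,\|\Theta_yF\|+CJ^{-1}\|F\|_\N^2\le CJ^{-1/2}\|F\|_\D^2 .
\]
Fix $J$ so that this is at most $\frac\epsilon3\|F\|_\D^2$.

By Lemma~\ref{lem:basic}(iii), the second sum contributes at most $\frac\epsilon3\|F\|_\D^2+C_\epsilon\sum_j\|Y^r(v^j)F\|^2$. Here $v^j$ is $\chi(r)^{-1/2}$ times the indicator of the $j$-th interval. These functions range over a precompact subset of $L^2(0,1)$. For large $K$ they are therefore uniformly close to combinations of $\varphi_1,\dots,\varphi_K$ with bounded coefficients. The errors are absorbed using $\|Y^r(v)F\|^2\le CN^{-1}\sum_x v_x^2\,\|F\|_\N^2$.
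\end{proof}

\subsection{Admissible operators}

A {\em factor at $x$} is one of the following operators, where $|y-x|\le R$: either $a_y$, which we call of the first kind, or $Nd_x$, or, if $x$ is near the boundary, $Na_y$.

\begin{definition}[Admissible operators]
An operator is admissible if it has the form
\begin{equation}\label{eq:adm}
\A=-N^2\sum_x\tilde c_xd_x+\sum_xT_x+\sum_{\operatorname{diam}B\le R}(\alpha_Ba_B+\alpha_B'a_B^*)
\end{equation}
with the following properties.
\begin{itemize}
\item $\tilde c_x$ is local at $x$ and does not act on the sites $x,x+1$.
\item $T_x$ is a sum of at most $C$ terms $p^*Oq$. Here $O$ is local at $x$, and $p,q$ are factors at $x$, at least one of them of the first kind.
\item $|\alpha_B|$ and $|\alpha'_B|$ are at most $CN$ if $B$ is near the boundary. Otherwise they are at most $C/N$ if $|B|=1$, and at most $C$ if $|B|\ne1$.
\end{itemize}
\end{definition}

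The terms of the first sum in \eqref{eq:adm} also have the form $p^*Oq$, with $p=q=Nd_x$.

\begin{lemma}[Form bounds]\label{lem:form}
Each of the three sums $\A'$ in \eqref{eq:adm} satisfies $|\ip G{\A'F}|\le C\|G\|_\D\|F\|_\D$. For every $\epsilon>0$, the last two also satisfy
\[
|\ip F{\A'F}|\le\epsilon\|F\|_\D^2+C_\epsilon\|F\|_\N^2 .
\]
For the last sum, both bounds survive if its matrix elements in the basis $(e^r_A)$ are multiplied by numbers of modulus at most one.
\end{lemma}

\begin{proof}
If $p_x$ is a factor at $x$, Lemma~\ref{lem:basic}(i) gives $\sum_x\|p_xF\|^2\le C\|F\|_\D^2$. For factors of the first kind the bound is $C\|F\|_\N^2$. This settles the first two sums.

In the last sum, replace the $\alpha$'s and the coefficients of $F$ and $G$ by their moduli. This does not increase any of the norms. The sets near the boundary contribute at most $C(\|G\|\|F\|_\D+\|G\|_\D\|F\|)$. The other sets with $|B|\le1$ give a bounded operator. The rest is dominated, entry by entry, by $V=C\sum_B\prod_{y\in B}(a_y+a_y^*)$. This is the matrix of the function in Lemma~\ref{lem:repl} for $r\equiv1/2$. That lemma and Lemma~\ref{lem:basic}(iii) give the second bound. The first follows from $\ip G{VF}\le\ip{F+G}{V(F+G)}$ and homogeneity.
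\end{proof}

\section{The similarity transformation}\label{sec:sim}

\subsection{Proof of Proposition~\ref{prop:traj}: the trajectory}\label{sec:traj}

Fix $0<\gamma_0<\min\bar D$. Let $\mathcal X^l$ be the space of complex functions $v$ on $(-\infty,0]\times[0,1]$ such that $e^{-\gamma_0t}v$ lies in the parabolic H\"older space $C^{l/2,l}$. The unknowns are $\xi=r-\bar\rho$ and $H$. We take them in $\mathcal X^{7/2}$, vanishing at $u=0,1$, and with $H'=H''=0$ at the two corners $t=0$, $u\in\{0,1\}$. Consider the map
\[
(\xi,H)\mapsto\Big(\dot H+\G(r,H),\ \ \dot\xi-\Phi(r)''+2(\sigma(r)H')',\ \ H(0)\Big).
\]
Its first two components lie in $\mathcal X^{3/2}$, and the first vanishes at the corners. The third lies in $C^{7/2}[0,1]$ and vanishes to second order at the ends. The map is a continuous polynomial that sends $0$ to $0$. Its derivative at $0$ is
\[
(\xi,H)\mapsto\Big(\dot H+\bar DH'',\ \ \dot\xi-(\bar D\xi)''+2(\bar\sigma H')',\ \ H(0)\Big).
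\]

This derivative is invertible. One first solves for $H$ backwards from $t=0$; the conditions at the corners are the required compatibility conditions. One then solves for $\bar D\xi$ forwards from $t=-\infty$, by cutting off the source in the distant past and passing to the limit. The two operators involved are $\mp\partial_t-\bar D\partial_u^2$, and $e^{\gamma_0t}(2-u^2)$ is a strict supersolution of both. The maximum principle thus gives uniqueness and a weighted uniform bound. The Schauder estimates on unit time intervals \cite[Chapter IV]{LSU} upgrade it to a bound in $\mathcal X^{7/2}$. The holomorphic inverse function theorem concludes the proof. \qed

\subsection{Action of the generator on exponentials}

For $v\in C^3[0,1]$ define
\[
\V[v]=N^2\sum_{x=0}^{N-1}c_x\big(e^{(v_{x+1}-v_x)(\eta_x-\eta_{x+1})}-1\big),\qquad s_x=\tfrac12c_x(\eta_x-\eta_{x+1})^2 .
\]
Each term is written as a multi-affine polynomial before the boundary values are inserted. Let $\LL^\dagger$ be the transpose of $\LL$ for the counting measure, and let $\logit\rho=\log\frac\rho{1-\rho}$. Suppose that $H$ vanishes at both ends, and that $\lambda(0)=\logit\rho_L$ and $\lambda(1)=\logit\rho_R$. Then
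\begin{equation}\label{eq:exp}
\LL e^{H\cdot\eta}=\V[H]\,e^{H\cdot\eta},\qquad \LL^\dagger e^{\lambda\cdot\eta}=\V[\lambda]\,e^{\lambda\cdot\eta}.
\end{equation}
The first identity is immediate. The second holds because the bulk terms of $\LL$ are symmetric, and the boundary terms are reversible for $e^{\lambda(0)\eta_1}$ and $e^{\lambda(1)\eta_{N-1}}$.

By Taylor's formula, \eqref{eq:grad} and a summation by parts,
\begin{equation}\label{eq:Vexp}
\V[v]=\sum_{x\in\Lambda}\big(v''_x\phi_x+v_x'^2s_x\big)+Nv'(0)\phi_0-Nv'(1)\phi_N+\sum_x\mathrm{err}_x .
\end{equation}
Here $\mathrm{err}_x$ depends on sites near $x$. It is $O(1)$ near the boundary and $O(1/N)$ elsewhere. At constant density $\rho$, the means of $\phi_x$ and $s_x$ are $\Phi(\rho)$ and $\sigma(\rho)$.

Now let $r$ be a Lipschitz profile that matches the reservoirs. The coefficient of $e^r_B$ in $\V[v]$ vanishes if $\operatorname{diam}B>R$. Otherwise, by \eqref{eq:Vexp}, it equals
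\begin{equation}\label{eq:coef}
\begin{cases}
N\HH(r,v)+O(1)&\text{if }B=\emptyset,\\
O(N)&\text{if $B$ is near the boundary},\\
\sqrt{\chi(r_x)}\,\G(r,v)_x+O(1/N)&\text{for the other }B=\{x\},\\
O(1)&\text{for all remaining }B .
\end{cases}
\end{equation}
All of this remains true for complex profiles and reservoir densities close to real ones.

\subsection{The conjugated generator}

Let $(r,H)$ be a pair of complex functions in a small $C^3$ neighbourhood of $(\bar\rho,0)$, with $H(0)=H(1)=0$. In this subsection $\LL$ has reservoir densities $r(0)$ and $r(1)$. Define a linear map $U=U[r,H]$ by
\[
U\big(e^{H\cdot\eta}e_A^r\big)=e_A,\qquad A\subset\Lambda .
\]
It is a tensor product of single-site maps. A dot denotes the derivative along the vector field \eqref{eq:ham}. Set
\begin{equation}\label{eq:A}
\A[r,H]=U\LL U^{-1}-\dot UU^{-1}-N\dot{\mathcal S},\qquad \dot{\mathcal S}:=\HH(r,H)+\int_0^1r\dot H\,du .
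\end{equation}
This operator is holomorphic in $(r,H)$, and $\A[\bar\rho,0]=\LL$.

\begin{proposition}[Cancellation of the large terms]\label{prop:frame}
The operator $\A=\A[r,H]$ is admissible, uniformly in $(r,H)$, with $\tilde c_x=Uc_xU^{-1}$.
\end{proposition}

\begin{proof}
{\em The mixed part.} Let $M_x$ be the matrix of the $x$-th tensor factor of $U$, from the basis $(1,\eta_x)$ to the basis $(1,e_{\{x\}})$. Then $M_xM_{x+1}^{-1}=1+Q/N$ with $Q$ bounded. For a bulk bond,
\[
U\pi_xU^{-1}=\big(M_xM_{x+1}^{-1}\otimes M_{x+1}M_x^{-1}\big)\hat\pi_x=\hat\pi_x+N^{-1}(Q\otimes1-1\otimes Q)\hat\pi_x+O(N^{-2}).
\]
Since $\tilde c_x$ acts on other sites,
\[
-N^2Uc_x\nabla_xU^{-1}=-N^2\tilde c_xd_x+NZ_x+O_x ,
\]
where $Z_x$ and $O_x$ are local and $Z_x$ anticommutes with $\hat\pi_x$. The first term equals its own mixed part, since it and its transpose kill $1$. Normal ordering commutes with relabelling of sites, so $Z_x^\circ$ also anticommutes with $\hat\pi_x$. By \eqref{eq:odd}, $NZ_x^\circ+O_x^\circ$ has the form required of $T_x$.

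For the two boundary bonds, $U\pi_xU^{-1}=\hat\pi_x+O(1/N)$, because $r$ matches the reservoirs and $H$ vanishes at the ends. The remainder is then $N$ times a local operator near the boundary, and its mixed part is again allowed. Finally, $\dot UU^{-1}$ is a sum of bounded single-site operators.

{\em The other terms.} Let $U_0=U[r,0]$. Since $U^{-1}1=e^{H\cdot\eta}$, the first identity in \eqref{eq:exp} gives
\[
\A1=U_0\big(\V[H]+\dot H\cdot\eta\big)-N\dot{\mathcal S}.
\]
Apply \eqref{eq:coef}. The constant of order $N$ cancels by the definition of $\dot{\mathcal S}$. The leading coefficients of the singletons cancel because $\dot H=-\G(r,H)$. So the constant term and the $\alpha'_B$ have the required size.

Next put $\lambda=\logit r-H$. The first equation in \eqref{eq:ham} reads $\dot r=(\sigma(r)(\lambda-H)')'$. Since $r'=\chi(r)(\lambda+H)'$, it follows that $\dot\lambda=\G(r,\lambda)$. For any functions $G$ and $V$,
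\[
\nu(UG)=\prod_x(1-r_x)\sum_\eta e^{\lambda\cdot\eta}G(\eta),\qquad \nu\big(U(VG)\big)=\nu\big(U_0V\cdot UG\big).
\]
The second identity in \eqref{eq:exp} therefore gives
\[
\A^\top1=U_0\big(\V[\lambda]-\dot\lambda\cdot\eta\big)+\text{const}.
\]
By \eqref{eq:coef} the singletons cancel again, so the $\alpha_B$ have the required size.
\end{proof}

\section{A norm adapted to the steady state}\label{sec:weight}

When $|\rho_L-\rho_R|$ is large, the lower order terms of $\LL$ need not be dominated by its principal part in $L^2(\nu)$. By Lemma~\ref{lem:repl}, only finitely many modes are responsible. We widen the reference measure in those modes.

\subsection{The weight}

Let $\varphi_k$ be the Dirichlet eigenfunctions of the Sturm--Liouville problem $(\bar\sigma\varphi_k)''=-E_k\bar\chi\varphi_k$. They are smooth and have dense span, and $0<E_1<E_2<\cdots$. Given $K\in\mathbb N$ and $\theta,\delta\in(0,1)$, let $Y^r=(Y^r(\varphi_k))_{k\le K}$, $Y=Y^{\bar\rho}$ and $\Sigma_{kl}=\int\bar\chi\varphi_k\varphi_l$. Define
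\[
X=(\Sigma+\theta)^{-1}Y,\qquad w=e^{X\cdot Y/4}\ge1,\qquad m=w^2\nu,\qquad \Omega=\{|X|\le\delta\sqrt N\}.
\]

\begin{proposition}[Weighted estimates]\label{prop:weight}
One can fix $K,\theta,\delta$ so that the following hold.
\begin{itemize}
\item[(i)] $\re\ip F{w\LL w^{-1}F}\le-\gamma\|F\|_\D^2+C\|F\|^2$ for all $F$ supported in $\Omega$.
\item[(ii)] $m(\Omega\cap\{|X|\ge a\})\le Ce^{-\gamma a^2}$ for all $a\ge0$.
\item[(iii)] $|\ip G{w\A w^{-1}F}|\le C\|G\|_\D\|F\|_\D$ for every admissible $\A$.
\end{itemize}
\end{proposition}

\begin{proof}
We start with (iii), which holds for any choice of the parameters. The function $b=(1+|X|)/\sqrt N$ is bounded, and $N\|bF\|^2\le C\|F\|_\N^2$ by Lemma~\ref{lem:basic}(iii). Changing $\eta$ at boundedly many sites multiplies $b$ by a bounded factor and changes $\log w$ by $O(b)$. A jump across a bond, or a change near the boundary, moves $Y$ only by $O(N^{-3/2})$, and so changes $\log w$ by $O(b/N)$. Hence $wOw^{-1}$ is bounded for local $O$. Using also Lemma~\ref{lem:basic}(ii), we get
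\begin{equation}\label{eq:comm}
\|(w^{\pm1}pw^{\mp1}-p)F\|\le C\|bF\|
\end{equation}
when $p$ is a factor or $p=N\nabla_x$. This takes care of the terms $p^*Oq$, of the sets $B$ near the boundary, and of those with $|B|\le1$.

For the other $B$, write $\log w=\ell_0+\sum_{y\in B}\ell_y\eta_y+O(1/N)$. Here $\ell_0$ and $\ell_y=O(b)$ depend only on sites outside $B$. Since $1/N\le b^2$,
\[
w^{\pm1}a_Bw^{\mp1}=a_B\pm\sum_{y\in B}\ell_y\,[\eta_y,a_y]\,a_{B\setminus\{y\}}+O(b^2),
\]
where the last operator only connects configurations that agree outside $B$. As $B\setminus\{y\}\ne\emptyset$, the last two terms contribute at most $C\|bG\|(\sum_{y\in B}\|a_yF\|+\|bF\|)$. The sum of this over $B$ is at most $C\|G\|_\N\|F\|_\N$. The terms $a_B^*$ are treated by taking adjoints. Lemma~\ref{lem:form} now gives (iii).

\smallskip
For (i) and (ii) we write $m$ as the $\eta$-marginal of a measure on $\mathbb R^K\times\{0,1\}^\Lambda$:
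\[
\mathbf m(d\xi,d\eta)=\text{const}\cdot\exp\big(\xi\cdot Y-\tfrac12\xi\cdot(\Sigma+\theta)\xi\big)\,d\xi\,\nu(d\eta).
\]
Given $\eta$, the vector $\xi-X$ is a centred Gaussian with covariance $(\Sigma+\theta)^{-1}$. Given $\xi$, the law of $\eta$ is $\nu_r$, where
\[
\logit r=\lambda^\xi:=\logit\bar\rho+N^{-1/2}\sum_{k\le K}\xi_k\varphi_k .
\]
Call $\xi$ good if $|\xi|\le2\delta\sqrt N$. We shall choose $\delta$ last, and so small that $\|\lambda^\xi-\lambda^0\|_{C^3}\le1$ for good $\xi$. The corresponding profiles $r$ then lie in a class that does not depend on $K$.

\smallskip
(i) We may assume that $F$ is real. Let $f=F/w$. By \eqref{eq:exp},
\begin{equation}\label{eq:gard}
2\ip F{w\LL w^{-1}F}=\mathbf m\big(\V[\lambda^\xi]f^2-\Gamma(f,f)\big).
\end{equation}
Moreover $\Gamma(f,f)\ge\gamma N^2\sum_x(\nabla_xf)^2$ pointwise. We have $|\V[\lambda^\xi]|\le CN^3\exp(C_K|\xi|N^{-3/2})$, and $f$ is supported in $\Omega$. By the Gaussian tail of $\xi-X$, the $\xi$ that are not good contribute at most $m(f^2)$ to \eqref{eq:gard}.

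Fix a good $\xi$. Since $r=\bar\rho+N^{-1/2}\bar\chi\sum_k\xi_k\varphi_k+O_K(|\xi|^2/N)$ in $C^2$, we have
\begin{gather}
\sqrt N\,\G(r,\lambda^\xi)=\sqrt N\,\frac{\Phi(r)''}{\chi(r)}=-\sum_kE_k\xi_k\varphi_k+O_K(\delta|\xi|),\label{eq:lin}\\
Y^r=Y-\Sigma\xi+O_K(\delta|\xi|)=\theta X-\Sigma(\xi-X)+O_K(\delta|\xi|).\label{eq:Yr}
\end{gather}
Expand $\V[\lambda^\xi]$ in the basis $e_B^r$ by \eqref{eq:coef}, and use the norms of $L^2(\nu_r)$. The constant term is exactly zero, because $\LL1=0$. The terms near the boundary contribute at most $C\|f\|\|f\|_\D$, by normal ordering and Lemma~\ref{lem:basic}(i). Up to such terms and a bounded function, the linear part is $Y^r(\sqrt N\G(r,\lambda^\xi))$. To it we apply \eqref{eq:lin}, and we bound the error by Lemma~\ref{lem:basic}(iii). To the rest we apply Lemma~\ref{lem:repl} with a small $\epsilon$. In view of Lemma~\ref{lem:basic}(ii), we obtain $K$ and $C_1\ge E_1$ such that
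\[
\nu_r\big(\V[\lambda^\xi]f^2\big)\le\tfrac12\nu_r\big(\Gamma(f,f)\big)+\nu_r(\Psi f^2),\qquad
\Psi=C+C_1|Y^r|^2-\sum_kE_k\xi_kY^r_k+C_K\delta^2|\xi|^2 .
\]
This fixes $K$. By \eqref{eq:Yr},
\[
\Psi\le(2C_1\theta^2-E_1\theta+C_K\delta)|X|^2+C_K\big(1+|\xi-X|^2+|X||\xi-X|\big).
\]
Choose $\theta=E_1/(8C_1)$ and then $\delta$ small. This gives $\Psi\le-\frac12E_1\theta|X|^2+C(1+|\xi-X|^2)$.

Given $\eta\in\Omega$, the vector $\xi$ is good with probability at least $1/2$. Integrating over $\xi$, we find that \eqref{eq:gard} is at most
\[
-\gamma\,m\Big(N^2\sum_x(\nabla_xf)^2+|X|^2f^2\Big)+Cm(f^2).
\]
Now (i) follows from \eqref{eq:comm} with $p=N\nabla_x$ and from Lemma~\ref{lem:basic}(ii).

\smallskip
(ii) For good $\xi$ we have $\log\nu(e^{\xi\cdot Y})\le\frac12\xi\cdot\Sigma\xi+C_K\delta|\xi|^2$. For small $\delta$, the $\xi$-marginal of $\mathbf m$ therefore has density at most $Ce^{-\theta|\xi|^2/4}$ on the good set. Given $\eta$, the event $|\xi-X|\le1$ has a fixed positive probability. These two facts give (ii).
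\end{proof}

\subsection{Concentration}

\begin{proposition}[Concentration]\label{prop:conc}
We have $\mu(\Omega^c)\le e^{-\gamma N}$.
\end{proposition}

\begin{proof}
{\em A Lyapunov function.} Put $\bar\eta_x=\eta_x-\bar\rho_x$ and $\bar\phi_x=\phi_x-\Phi(\bar\rho_x)$. Define $q_0,\dots,q_{N-1}$ by $q_{x-1}-q_x=\bar\eta_x/N$ and $\sum q_x=0$, and let $W=\sum q_x^2$. A summation by parts gives $|X|^2\le CW$. It is thus enough to show that $\mu(W\ge aN)$ is exponentially small for each $a>0$.

A jump across the bond $x$ changes $W$ by $\pm2q_x/N+N^{-2}(1-1/N)$, with the plus sign for a jump to the right. By \eqref{eq:grad}, and since $\Phi(\bar\rho)$ is affine,
\begin{equation}\label{eq:LW}
\tfrac12\LL W=\sum_{x\in\Lambda}(s_x-\bar\eta_x\bar\phi_x)+Nq_0\bar\phi_0-Nq_{N-1}\bar\phi_N+O(1).
\end{equation}
We claim that every probability measure $\zeta=g^2\nu$ satisfies
\begin{equation}\label{eq:lyap}
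\zeta(\LL W)\le-\gamma\,\zeta(W)+C\big(\|g\|_\D+\sqrt N\big).
\end{equation}

Up to errors $O(1/N)$, the bounded function $q_0$ does not depend on the first $R$ sites and $\bar\phi_0$ has $\nu$-mean zero. The same holds at the right end. By normal ordering and Lemma~\ref{lem:basic}(i), the boundary terms of \eqref{eq:LW} contribute at most $C\|g\|_\D$.

Divide $\Lambda$ into blocks of length between $\sqrt N$ and $2\sqrt N$. Let $\varrho_x$ be the empirical density of the block containing $x$. Exchanging $y$ and $y+1$ moves $\zeta$ by at most $C(\|\nabla_yg\|+1/N)$ in total variation. So any transposition within a block $I$ moves it by at most $C(\sum_{y\in I}\|\nabla_yg\|+N^{-1/2})$. With an error of that size, we may average a local monomial of degree $j$ over all positions of its variables in $I$, and so replace it by $\varrho_x^j$. Only $O(\sqrt N)$ terms of \eqref{eq:LW} are not supported in a single block. Hence, with total error $C(\|g\|_\D+\sqrt N)$, each $s_x-\bar\eta_x\bar\phi_x$ may be replaced by its mean at constant density $\varrho_x$. By \eqref{eq:einstein} this mean is
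\[
-(\varrho_x-\bar\rho_x)\big(\Phi(\varrho_x)-\Phi(\bar\rho_x)\big)\le-\gamma(\varrho_x-\bar\rho_x)^2 .
\]
Finally $|q_x|\le\frac2N\sum_y|\varrho_y-\bar\rho_y|+CN^{-1/2}$, so that $W\le C\sum_y(\varrho_y-\bar\rho_y)^2+C$. This proves \eqref{eq:lyap}.

\smallskip
{\em Use of stationarity.} The expression $\mathbb H(G)=e^{-G}\LL e^G$ is convex in $G$ and unchanged by adding a constant to $G$. For $0<\alpha\le1$ we have $\mathbb H(\alpha W)\le\alpha\LL W+C\alpha^2(W+1)$. Fix $\alpha$ so small that $\zeta(\mathbb H(\alpha W))$ also obeys a bound of the form \eqref{eq:lyap}. Since $|\V[\lambda^0]|\le CN$, for $g>0$ we also have
\[
\zeta\big(\mathbb H(\log g)\big)=\tfrac12\nu\big(\V[\lambda^0]g^2-\Gamma(g,g)\big)\le-\gamma\|g\|_\D^2+CN .
\]
Let $\psi=d\mu/d\nu>0$ and $0<\beta<1/4$. Define $G$, $Z$ and $g$ by
\[
(1-\beta)G=\beta\log\psi+(1-2\beta)\alpha W,\qquad Z=\mu(e^G),\qquad g^2=\psi e^G/Z .
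\]
Then $G=2\beta\log g+(1-2\beta)\alpha W+\beta\log Z$. By stationarity and convexity,
\[
0=Z^{-1}\mu(\LL e^G)=\zeta(\mathbb H(G))\le2\beta\,\zeta\big(\mathbb H(\log g)\big)+(1-2\beta)\,\zeta\big(\mathbb H(\alpha W)\big).
\]
Hence $\zeta(W)\le C\beta N$ for large $N$, with $C$ independent of $\beta$.

Jensen's inequality gives $\log Z\le\zeta(G)$. Since $g^2\le e^{CN}$, it follows that $\log Z\le C\beta N$. Splitting according to whether $\psi\le e^{-N}$, we obtain
\[
\mu(W\ge aN)\le e^{-N}+Z\exp\big(2\beta N-\tfrac12\alpha aN\big).
\]
For small $\beta$ this is exponentially small.
\end{proof}

\subsection{The killed process}

For $\psi$ supported in $\Omega$, let $|\psi|_w=\|\psi/w\|$ and $Q_t\psi=\exp(t1_\Omega\LL^\top1_\Omega)\psi$. The semigroup $Q_t$ evolves the density of the process killed on leaving $\Omega$, so it contracts $L^1(\nu)$.

\begin{proposition}[Density of the steady state]\label{prop:killed}
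\begin{itemize}
\item[(i)] $\nu(|\psi|)\le C|\psi|_w$, and $|Q_t\psi|_w\le C|\psi|_w$ for all $t\ge0$.
\item[(ii)] There is $\psi^*$ supported in $\Omega$ with $|\psi^*|_w\le C$ and $\nu(|\psi^*-d\mu/d\nu|)\le e^{-\gamma N}$.
\item[(iii)] If $|F|\le1$, then $\mu(|F|)\le C\|F\|^\gamma+e^{-\gamma N}$.
\end{itemize}
\end{proposition}

\begin{proof}
The first bound in (i) follows from Cauchy--Schwarz and Proposition~\ref{prop:weight}(ii).

Bonami's inequality \cite[Chapter 10]{OD} states that $\|F\|_{L^4(\nu)}\le C^j\|F\|$ for $F$ of degree at most $j$. By duality and H\"older's inequality, the projection of a function $g$ on degrees at most $j$ has squared norm at most $C^{2j}\nu(|g|)\|g\|$. The rest of $g$ has squared norm at most $j^{-1}\|g\|_\N^2$. So, for every $\epsilon>0$,
\[
\|g\|^2\le\epsilon\|g\|_\D^2+C_\epsilon\,\nu(|g|)^2 .
\]
Apply this to $g=Q_t\psi/w$, for which $\nu(|g|)\le\nu(|\psi|)$. With Proposition~\ref{prop:weight}(i) we get $\frac d{dt}\|g\|^2\le-\|g\|^2+C\nu(|\psi|)^2$. Therefore
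\begin{equation}\label{eq:Q}
|Q_t\psi|_w^2\le e^{-t}|\psi|_w^2+C\nu(|\psi|)^2 ,
\end{equation}
which completes (i).

For (ii) take $\psi^*=Q_{N^2}(1_\Omega\,d\mu/d\nu)$. Since $d\mu/d\nu\le e^{CN}$, \eqref{eq:Q} gives $|\psi^*|_w\le C$. The $L^1$ distance in (ii) is the probability that the stationary process visits $\Omega^c$ before time $N^2$. The stationary rates of entering and leaving $\Omega^c$ are equal, so this probability is at most $CN^5\mu(\Omega^c)$. Now use Proposition~\ref{prop:conc}.

By (ii), $\mu(|F|)\le C\|w1_\Omega F\|+e^{-\gamma N}$. By Proposition~\ref{prop:weight}(ii), $\|w1_\Omega F\|^2\le e^{Ca^2}\|F\|^2+Ce^{-\gamma a^2}$. The choice $e^{Ca^2}=1/\|F\|$ gives (iii).
\end{proof}

\section{Regularity at short times}\label{sec:reg}

We show that $e^{t\LL}\eta_x$ is a smooth function of $x$ on the scale $N\sqrt t$. The dynamics is translation invariant in the bulk, but the profile is not. To compensate for this we use complex translates of the profile.

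Since $\Phi$ is a polynomial and $\Phi'>0$ on $[0,1]$, the profile $\bar\rho$ is holomorphic near $[0,1]$. For small $z\in\mathbb C$ the pair $(\bar\rho(\cdot+z),0)$ is a fixed point of \eqref{eq:ham}. Therefore
\[
\LL^z:=\A[\bar\rho(\cdot+z),0]
\]
reduces to the first term of \eqref{eq:A}. It is admissible and holomorphic in $z$, and $\LL^0=\LL$. Since $\LL^z1=0$, it has no terms $a_B^*$. Throughout this section $\epsilon\in(0,1)$ is fixed and $t=N^{-\epsilon}$.

\begin{lemma}[Energy and locality]\label{lem:local}
There are $z_*,\vartheta_*>0$ such that the following hold for $|z|\le z_*$ and $F_s=e^{s\LL^z}F_0$.
\begin{itemize}
\item[(i)] For fixed $0<\vartheta'<\vartheta\le\vartheta_*$,
\[
\sup_{s\le t}\|e^{\vartheta'\N}F_s\|^2+\int_0^t\|e^{\vartheta'\N}F_s\|_\D^2\,ds\le C\|e^{\vartheta\N}F_0\|^2 .
\]
\item[(ii)] If $F_0=e_A$ with $1\le|A|\le n$, then for all $s\le t$ and all $y$,
\[
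\|a_ye^{\vartheta_*\N/2}F_s\|\le C_n\exp\big(-N^{\epsilon/4-1}\dist(y,A)\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $0\le b\le N$, let $\mathcal E$ be the diagonal operator whose eigenvalue on $e_B$ is
\[
\mathcal E(B)=\exp\Big(\frac bN\max_{y\in B}\dist(y,A)\Big),\qquad\mathcal E(\emptyset)=1 .
\]
Let $\A=e^{\vartheta\N}\LL^ze^{-\vartheta\N}$ with $0\le\vartheta\le\vartheta_*$. We claim that
\begin{equation}\label{eq:davies}
\re\ip G{\mathcal E\A\mathcal E^{-1}G}\le-\gamma\|G\|_\D^2+C_2(1+b^2)\|G\|_\N^2 .
\end{equation}
The operator $\A$ is admissible, with $\tilde c_x=c_x+O(\vartheta_*+z_*)$. For small $\vartheta_*$ and $z_*$, its first sum has real part at most $-\gamma\D$. So for $b=0$ the claim follows from Lemma~\ref{lem:form}. Since $\mathcal E(B)$ increases with $B$, conjugation by $\mathcal E$ only reduces the matrix elements of the terms $a_B$. Lemma~\ref{lem:form} still covers them.

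Now let $T=p^*Oq$ be any other term, acting on an interval $J$ of bounded length. Let $\Pi$ project on the labels that meet $J$. Then $T=\Pi T\Pi$, and $T$ commutes with the diagonal operator with eigenvalues $\mathcal E(B\cup J)$. If $B$ meets $J$, then $\log\mathcal E(B\cup J)-\log\mathcal E(B)=O(b/N)$. Hence
\[
\mathcal ET\mathcal E^{-1}=(1+\epsilon_1)T(1+\epsilon_2),
\]
where the $\epsilon_i$ are diagonal and $|\epsilon_i|\le Cb\,\Pi/N$. Factors have norm at most $2N$, and the sum of $\|\Pi G\|^2$ over all terms is at most $C\|G\|_\N^2$. The total error is thus at most $Cb\|G\|_\N\|G\|_\D+Cb^2\|G\|_\N^2$. This proves \eqref{eq:davies}.

Let $\vartheta_s=\vartheta-C_2(1+b^2)s$ and $G_s=\mathcal Ee^{\vartheta_s(\N+1)}F_s$. As long as $\vartheta_s\ge0$, \eqref{eq:davies} gives $\frac d{ds}\|G_s\|^2\le-2\gamma\|G_s\|_\D^2$. Taking $b=0$ gives (i). Taking $\vartheta=\vartheta_*$ and $b=N^{\epsilon/4}$ gives (ii), because $b^2t\to0$.
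\end{proof}

\begin{proposition}[Smoothing]\label{prop:smooth}
Let $\Delta$ be the forward difference in $x$. For every $k\ge1$, uniformly for $x/N$ in compact subsets of $(0,1)$,
\[
\|e^{t\LL}\Delta^k\eta_x\|\le C_k(N\sqrt t)^{-k}.
\]
\end{proposition}

\begin{proof}
Let $S$ be the unitary operator that shifts labels cyclically in $\Lambda$, so that $Se_B=e_{B+1}$. We first show that
\begin{equation}\label{eq:shift}
\|(S-1)F\|^2\le2N^{-2}\ip F{\N\D F}.
\end{equation}
In terms of the coefficients of $F$, the left side is $\sum_B|F(B+1)-F(B)|^2$. If $N-1\notin B$, pass from $B$ to $B+1$ by moving the points one at a time, starting from the right. This path has $|B|$ steps, and any one of its steps determines $B$. By Cauchy--Schwarz these sets contribute at most $\sum_{y=1}^{N-2}\ip F{\N d_yF}$. The sets containing $N-1$ contribute at most $2\ip F{(n_1+n_{N-1})F}$. This proves \eqref{eq:shift}.

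The term of $\LL^z$ belonging to the bond $y$ kills $e_B$ unless $B$ meets $\{y,y+1\}$. By translation invariance of the rates, it follows that
\[
(\LL^zS-S\LL^{z+1/N})\,e_B=0\qquad\text{if no site of $B$ is near the boundary.}
\]
The operator on the left has norm $O(N^3)$, also after conjugation by $e^{\vartheta_*\N/2}$. Put $F_j^z(s)=e^{s\LL^z}(S-1)^je_{\{x\}}$. Duhamel's formula and Lemma~\ref{lem:local} give, for $s\le t$, $j<k$ and $|z|\le z_*/2$,
\begin{equation}\label{eq:rec}
F^z_{j+1}=S\big(F_j^{z+1/N}-F_j^z\big)+(S-1)F_j^z+O(N^{-\infty}).
\end{equation}
The error is measured in the norm $\|e^{\vartheta_*\N/4}\cdot\|$, and is smaller than any power of $1/N$.

Let $\tau=t/k$ and $\vartheta_j=4^{-j-1}\vartheta_*$, and define
\[
M_j=\sup\big\{\|e^{\vartheta_j\N}F_j^z(s)\|:\ |z|\le2^{-j-1}z_*,\ j\tau\le s\le t\big\}.
\]
By Lemma~\ref{lem:local}(i), $M_0\le C$. Let $|z|\le2^{-j-2}z_*$. The same lemma, applied from time $j\tau$, provides $s\in[j\tau,(j+1)\tau]$ such that
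\[
\|e^{3\vartheta_j\N/4}F_j^z(s)\|_\D\le CM_j/\sqrt\tau .
\]
We estimate \eqref{eq:rec} at this time $s$, in the norm $\|e^{\vartheta_j\N/2}\cdot\|$. The first term is at most $CM_j/N$, by Cauchy's estimate in $z$. The second is at most $CM_j/(N\sqrt\tau)$, by \eqref{eq:shift}. Applying Lemma~\ref{lem:local}(i) from time $s$ onwards, we conclude that
\[
M_{j+1}\le\frac{CM_j}{N\sqrt t}+O(N^{-\infty}).
\]
At $z=0$ this gives $\|e^{t\LL}\Delta^je_{\{x\}}\|\le C(N\sqrt t)^{-j}$ for all $j\le k$. Finally $\eta_x=\bar\rho_x+\sqrt{\bar\chi_x}\,e_{\{x\}}$, with smooth coefficients, so the discrete Leibniz rule proves the claim.
\end{proof}

\section{Proof of the results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:zero}: zero-free region}

Let $(r,H)$ be the trajectory of Proposition~\ref{prop:traj}. Let $U_t$ and $\A_t$ be the corresponding operators, and put $\mathcal S_t=\int_{-\infty}^t\dot{\mathcal S}$. By \eqref{eq:decay}, $|\mathcal S_t|\le C\|h\|e^{\gamma t}$. Integrating $r\dot H$ by parts in time and using \eqref{eq:ham}, we find $\mathcal S_0=P(h)$.

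\paragraph{A bounded amplitude.}
By Propositions~\ref{prop:frame} and~\ref{prop:weight}(iii), the form of $w\A[r,H]w^{-1}$ is a bounded holomorphic function of $(r,H)$ near $(\bar\rho,0)$. The Schwarz lemma and \eqref{eq:decay} give
\begin{equation}\label{eq:pert}
|\ip G{w(\A_t-\LL)w^{-1}F}|\le C\|h\|e^{\gamma t}\|G\|_\D\|F\|_\D .
\end{equation}
The same bound holds for the transposed operator. Define $\psi_t$ for $-N^2\le t\le0$ by
\[
\dot\psi_t=1_\Omega\A_t^\top\psi_t,\qquad\psi_{-N^2}=\psi^* .
\]
On a unit interval $[j,j+1]$ compare $g=\psi_t/w$ with $g^0=Q_{t-j}\psi_j/w$. For small $\|h\|$, Proposition~\ref{prop:weight}(i) and \eqref{eq:pert} give
\[
\frac d{dt}\|g\|^2\le-\gamma\|g\|_\D^2+C\|g\|^2,\qquad
\frac d{dt}\|g-g^0\|^2\le C\|g-g^0\|^2+Ce^{2\gamma j}\|g\|_\D^2 .
\]
The first inequality bounds $\sup\|g\|^2+\int\|g\|_\D^2$ on the interval by $C|\psi_j|_w^2$. The second then yields
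\[
|\psi_{j+1}-Q_1\psi_j|_w\le Ce^{\gamma j}|\psi_j|_w .
\]
By Proposition~\ref{prop:killed}(i), the norm $\sup_{s\ge0}|Q_s\psi|_w$ is equivalent to $|\psi|_w$, uniformly in $N$. In this norm $Q_1$ is a contraction. Since $\prod_{j<0}(1+Ce^{\gamma j})<\infty$, we conclude that
\begin{equation}\label{eq:ampl}
|\psi_t|_w\le C\qquad\text{for }-N^2\le t\le0 .
\end{equation}

\paragraph{Comparison with the true dynamics.}
For $t\le0$ let $F_t=e^{-t\LL}e^{h\cdot\eta}$, and consider
\[
J(t)=e^{N\mathcal S_t}\,\nu\big(\psi_t\;U_tF_t\big).
\]
We have $\|F_t\|_\infty\le e^{\|h\|N}$. Since $U_t$ is a tensor product, $\|U_t-1\|_{\infty\to\infty}\le\exp(CN\|h\|e^{\gamma t})-1$. By Proposition~\ref{prop:killed}(ii) and the stationarity of $\mu$,
\[
J(-N^2)=Z_N(h)+O\big(e^{-\gamma N+C\|h\|N}\big).
\]
At $t=0$ the map $U_t$ sends $e^{h\cdot\eta}$ to $1$. Hence $J(0)=e^{NP(h)}\nu(\psi_0)$, and $|\nu(\psi_0)|\le C$ by \eqref{eq:ampl}. In between, the definition \eqref{eq:A} gives
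\[
\dot J=-e^{N\mathcal S_t}\,\nu\big(1_{\Omega^c}\,\A_t^\top\psi_t\;U_tF_t\big).
\]
The operator $\A_t^\top$ is a sum of $O(N)$ terms of norm $O(N^2)$, each acting on boundedly many sites. So only the values of $\psi_t$ on $\Omega\cap\{|X|\ge\delta\sqrt N/2\}$ enter this formula. By \eqref{eq:ampl}, Cauchy--Schwarz and Proposition~\ref{prop:weight}(ii), the $L^1(\nu)$ norm of $\psi_t$ on that set is at most $e^{-\gamma N}$. Thus $|\dot J|\le e^{-\gamma N+C\|h\|N}$.

Since $|P(h)|\le C\|h\|$, these bounds show that on a small ball, independent of $N$,
\[
\big|Z_N(h)e^{-NP(h)}\big|\le C .
\]

\paragraph{Conclusion.}
The function $Z_Ne^{-NP}$ is holomorphic and equals $1$ at $h=0$. By the Schwarz lemma it differs from $1$ by at most $C\|h\|$. This gives \eqref{eq:zero} on a smaller ball. To obtain \eqref{eq:smeared}, apply Cauchy's estimate to $(\log Z_N-NP)(\sum_iz_ih_i)$ on the polydisc $|z_i|\le\varepsilon_0/(n\|h_i\|)$, and use $n^n\le e^nn!$. \qed

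\subsection{Proof of Theorem~\ref{th:corr}: long-range correlations}

Fix $0<\epsilon<1/(5n+1)$ and $t=N^{-\epsilon}$, and let $k$ be a large integer. Choose $g\in C_c^\infty(-1,1)$ with $\int g=1$ and $\int u^jg(u)\,du=0$ for $1\le j<k$. For a scale $\ell\in[t/4,t]$ put
\[
g_{\ell,u}=\ell^{-1}g\big((\cdot-u)/\ell\big),\qquad\eta_x^\ell=N^{-1}g_{\ell,x/N}\cdot\eta .
\]
Let $(x_1,\dots,x_n)/N$ lie in a compact subset of $\mathcal O_n$.

\paragraph{From sites to averages.}
Fix $i$ and let $F=\eta_{x_i}-\eta_{x_i}^\ell$, which is bounded. By Newton's interpolation formula and Proposition~\ref{prop:smooth}, for $|y|\le N\ell$,
\[
e^{t\LL}\eta_{x_i+y}=\sum_{j<k}\binom yj\,e^{t\LL}\Delta^j\eta_{x_i}+O\big((\ell/\sqrt t)^k\big)\qquad\text{in }L^2(\nu).
\]
By Poisson summation, $\sum_y(N\ell)^{-1}g(y/N\ell)\binom yj=\delta_{j,0}+O(N^{-\infty})$. Hence $\|e^{t\LL}F\|\le CN^{-k\epsilon/2}$. By Proposition~\ref{prop:killed}(iii) we can fix $k$, independently of the compact set, so that
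\[
\mu(|e^{t\LL}F|)\le CN^{-n}.
\]

Let $G$ be a product, over some indices $j\ne i$, of variables $\eta_{x_j}$ or $\eta^\ell_{x_j}$. By stationarity,
\[
\mu(FG)=\mu\big(e^{t\LL}F\;e^{t\LL}G\big)+\int_0^t\mu\big(\Gamma(e^{s\LL}F,e^{s\LL}G)\big)\,ds .
\]
The first term is $O(N^{-n})$. In the second, each bond contributes a product of two bounded increments, and the bond is at distance at least $\gamma N$ from the support of $F$ or from that of $G$. Both functions are combinations of the $e_A$ with $|A|\le n$, with absolutely summable coefficients uniformly in $N$. By Lemma~\ref{lem:local}(ii), one of the two increments is $O(N^{-\infty})$ in $L^2(\nu)$. By Proposition~\ref{prop:killed}(iii), it is also $O(N^{-\infty})$ in $L^1(\mu)$.

Thus $\mu(FG)=O(N^{-n})$. Replacing the variables one at a time, we see that the joint moments of the $\eta_{x_i}$ and of the $\eta_{x_i}^\ell$ agree up to $O(N^{-n})$. The same is then true of their joint cumulants.

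\paragraph{The limit.}
Let $f^\ell(u)=P_n[g_{\ell,u_1},\dots,g_{\ell,u_n}]$. Since $\|g_{\ell,u}\|\le C\ell^{-5}$, the previous step and \eqref{eq:smeared} give
\begin{equation}\label{eq:final}
N^{n-1}\kappa_n(\eta_{x_1},\dots,\eta_{x_n})=f^\ell(x/N)+O(N^{-1+5n\epsilon}).
\end{equation}
The left side does not depend on $\ell$. The function $f^\ell$ does not depend on $N$, and has Lipschitz constant $O(\ell^{-5n-1})$. Given a small $\ell$ and $\ell'\in[\ell/2,\ell]$, apply \eqref{eq:final} to both scales with $N=\lfloor\ell^{-1/\epsilon}\rfloor$. On compact subsets of $\mathcal O_n$ we get
\[
|f^\ell-f^{\ell'}|\le C\ell^{1/\epsilon-5n-1}.
\]
Summing over dyadic scales shows that $f^\ell$ converges locally uniformly, at this rate, to a continuous function $f_n$.

If $h_1,\dots,h_n\in C_c^\infty(0,1)$ have disjoint supports, then $\int f^\ell\prod_ih_i$ is the value of $P_n$ at the mollified functions $h_i$. Letting $\ell\to0$ gives \eqref{eq:kernel}. In particular $f_n$ does not depend on $g$ or $\epsilon$. Replacing $f^\ell$ by $f_n$ in \eqref{eq:final} leaves an error $O(N^{-1+(5n+1)\epsilon})$. Since $\epsilon$ can be taken arbitrarily small, the theorem follows. \qed

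\subsection{Proof of Corollary~\ref{cor:univ}: universality classes}

To first order in $h$ we have $H(-s)=h_s:=\exp(s\bar D\partial_u^2)h$. To second order, \eqref{eq:ham} gives $\frac d{dt}\int H(r-\bar\rho)=2\int\bar\sigma H'^2$. Inserting this in \eqref{eq:P}, we find $P_1[h]=\int h\bar\rho$ and
\[
P_2[h,h]=2\int_0^\infty\!\!\int\bar\sigma\,h_s'^2\,du\,ds=\int\bar\chi h^2\,du+\int_0^\infty\!\!\int\bar\sigma''h_s^2\,du\,ds .
\]
The last step uses $\frac d{ds}\int\bar\chi h_s^2=-2\int\bar\sigma h_s'^2+\int\bar\sigma''h_s^2$. This proves $f_1=\bar\rho$ and, by polarization, \eqref{eq:f2}.

The function $P$ depends on the rates only through $D$. Multiplying $D$ by a constant rescales time in \eqref{eq:ham} and leaves \eqref{eq:P} unchanged. So proportional diffusivities give the same $f_n$. Conversely, $D(\bar\rho)\bar\rho'$ is a non-zero constant. Hence $f_1$ determines $D$ up to a factor between $\rho_L$ and $\rho_R$, and therefore everywhere, since $D$ is a polynomial. \qed

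\end{document}
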